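\documentclass[12pt]{amsart}

\usepackage{amsthm,amssymb}

\theoremstyle{plain}
\newtheorem*{Thmtensor}{Theorem 3.3.1}
\newtheorem*{Thmsc}{Theorem 3.2.2}
\newtheorem*{Corspin}{Corollary 3.3.3}
\newtheorem*{Thmpadic}{Theorem 4.2.2}
\newtheorem{Thm}[subsubsection]{Theorem}
\newtheorem{Prop}[subsubsection]{Proposition}
\newtheorem{Lem}[subsubsection]{Lemma}
\newtheorem{Cor}[subsubsection]{Corollary}

\newcommand{\ol}{\overline}
\newcommand{\mcl}{\mathcal}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\A}{\mathbf{A}}
\newcommand{\K}{\mathbf{K}}
\newcommand{\V}{\mathbf{V}}
\newcommand{\Fp}{\mathbf{F}_p}
\newcommand{\Ql}{\overline{\mathbf{Q}}_{\ell}}
\newcommand{\Qpbar}{\overline{\mathbf{Q}}_{p}}
\newcommand{\hh}{\mathfrak{h}}

\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\SO}{SO}
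\DeclareMathOperator{\Spin}{Spin}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Sat}{Sat}
\DeclareMathOperator{\Exp}{Exp}
\DeclareMathOperator{\Schur}{Schur}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\cris}{cris}

\title{On tensor products of geometric origin in characteristic $p$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $F$ be a finitely generated field of characteristic $p$ and let $\ell$ be a prime, possibly equal to $p$. We show that when the tensor product of two non-zero $\ell$-adic representations of $G_F$ comes from algebraic geometry, so do the two factors, after twisting them by a character and its inverse. The same holds for Schur functors. Behind this is a positive answer, for Galois representations in characteristic $p$, to Serre's question on the simple connectedness of the motivic Galois group. It gives Kuga-Satake representations of geometric origin in every cohomological degree.
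\end{abstract}

\maketitle

\section*{Introduction}

Let $F$ be a finitely generated field of characteristic $p$, let $G_F$ be its absolute Galois group, and let $\ell\neq p$ be a prime. We call a $\Ql$-linear representation of $G_F$ \emph{geometric} if it can be obtained from the groups $H^i_c(Y_{\ol F},\Ql)$, for varieties $Y$ over $F$, by taking sub-quotients, direct sums, tensor products and duals. Di Matteo \cite{DM13}, answering a question that goes back to Mazur, showed that the factors of a de Rham or crystalline tensor product have the same property up to a twist. Those properties are local consequences of coming from geometry. Here we ask the question for geometric origin itself. The new difficulty is that one has to produce varieties whose cohomology is not generated by that of the varieties given. Our answer is the following.

\begin{Thmtensor}
Let $V$ and $V'$ be non-zero $\Ql$-linear representations of $G_F$. If $V\otimes V'$ is geometric, then $V(\mu^{-1})$ and $V'(\mu)$ are geometric for some character $\mu:G_F\to\Ql^\times$.
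\end{Thmtensor}

Likewise, $V$ is geometric up to a twist as soon as some $\Schur^u(V)$ of dimension at least $2$ is geometric (corollary \ref{schur}). Both results come from a statement about monodromy groups.

\begin{Thmsc}
Let $G$ be a simply connected semi-simple group over $\Ql$ and let $\rho:G_F\to G(\Ql)$ have Zariski dense image. If $\Ad\circ\rho$ is geometric, then $r\circ\rho$ is geometric for every algebraic representation $r$ of $G$.
\end{Thmsc}

Serre asked in \cite[\S 8]{Ser94} whether the connected motivic Galois group has a simply connected derived group, and Patrikis \cite{Pat19} made this into a lifting conjecture generalizing the Kuga-Satake construction. Corollary \ref{serre} proves both statements for the category of semi-simple geometric representations of $G_F$. The model case reads as follows.

\begin{Corspin}
Let $Y/F$ be smooth and projective, and let $V$ be a sub-quotient of $H^{2i}(Y_{\ol F},\Ql(i))$ with an invariant non-degenerate quadratic form. Then $V$ lifts to $\Spin(V)$ over a finite extension of $F$, and the spin representations of any such lift are geometric.
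\end{Corspin}

For $\ell=p$, geometric representations are defined using the groups $H^i(Y_{\ol F},\Q_p(j))$ of smooth projective varieties. Their monodromy groups have large centers, and $\mu$ is harder to normalize. Companions and the parabolicity theorem of D'Addezio allow us to treat this case too.

\begin{Thmpadic}
Let $V$ and $V'$ be non-zero $\Qpbar$-linear representations of $G_F$. If $V\otimes V'$ is geometric, then $V(\mu^{-1})$ and $V'(\mu)$ are geometric for some character $\mu:G_F\to\Qpbar^\times$.
\end{Thmpadic}

To prove theorem \ref{sc}, we fiber a model of $F$ in curves, $X\to S$, and let $E$ be the local system given by a minuscule representation of $G$. On each closed fiber we write down a Hecke operator for $\PGL_n$ from the coefficients of some Rankin-Selberg $L$-functions. Its definition involves only $\End(E)$, which is geometric, and this makes its kernel a geometric trace function in all the variables, including the point of $S$. By Lafforgue's theorem, the operator is a non-zero multiple of the projector onto the cusp forms attached to the twists of $E$ and $E^*$. Composing it with the standard Hecke operators at two points $x$ and $y$ then shows that $E_x\otimes E_y^*$ is geometric. We fix $y$ and conclude by induction on the dimension.

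In transcendence degree $1$ and for $\ell\neq p$, these results follow from \cite{Laf02}, where every irreducible local system on a curve with determinant of finite order is shown to be geometric. The corresponding statement in higher dimension is an open question (see \cite{Dri12}), which theorem \ref{sc} reduces to adjoint representations. Drinfeld \cite{Dri18} proved the simple connectedness of the group attached to all semi-simple local systems, geometric or not. In characteristic $0$, lifts with good local properties were constructed in \cite{Win95} and \cite{Pat19}, and lifts coming from geometry were found for K3 surfaces in \cite{Del72} and for Mumford's abelian fourfolds in \cite{Noo01}. Our Hecke operator was suggested by Beilinson's spectral projector in the geometric Langlands program (see \cite{AGK20}), and the use of poles of $L$-functions to select part of a spectrum is the theme of \cite{Lan04}. We do not settle the question over number fields or $p$-adic fields, and we do not show that the sub-quotients which we find are cut out by algebraic cycles.

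\section{Notation and generalities}

\subsection{Notation}\label{notation}
The letters $F$, $K$ and $L$ denote finitely generated extensions of $\Fp$, and $k$ denotes a finite one. A variety is a separated scheme of finite type over a field. A \emph{model} of $F$ is a smooth connected $\Fp$-variety with function field $F$. We fix a prime $\ell\neq p$ and an isomorphism $\Ql\simeq\mathbf{C}$, hence a square root of $p$.

Until section \ref{padic}, representations are continuous, finite-dimensional, $\Ql$-linear and defined over a finite extension of $\Q_\ell$. The \emph{monodromy group} of a representation is the Zariski closure of its image. Frobenius elements are geometric ones. For an $\ell$-adic unit $\alpha$, we write $\alpha^{\deg}$ for the character of $G_{\Fp}$ sending Frobenius to $\alpha$, and for its pull-backs. A \emph{Weil number} of weight $w\in\Z$ is an algebraic number which is a unit at the finite places not dividing $p$ and has absolute value $p^{w/2}$ at all infinite places.

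If $\chi$ is a character and $N\geq1$, then there is a character $\mu$ such that $\mu^N\chi^{-1}$ has finite order. Indeed, the values of $\chi$ lie in the product of a finite group and a free $\Z_\ell$-module of principal units, and one can extract $N$-th roots of the elements of a basis.

We use two consequences of \cite[1.3.4, 1.3.12]{Del80}, for a normal connected $\Fp$-variety $X$. Every character of $\pi_1(X)$ is the product of some $\alpha^{\deg}$ and a character of finite order. The monodromy group of an irreducible representation of $\pi_1(X)$ with determinant of finite order has semi-simple identity component.

\subsection{Geometric representations}
Geometric representations were defined in the introduction. By de Jong's theorem on alterations \cite{dJ96}, the K\"unneth formula and Poincar\'e duality, an irreducible representation is geometric if and only if it is a sub-quotient of $H^i(Y_{\ol F},\Ql(j))$ for some smooth projective $Y/F$. (A variety over a purely inseparable extension can be replaced by a Frobenius twist.) It is then pure of weight $i-2j$. A homomorphism $\rho$ from $G_F$ to an algebraic group is called geometric if $r\circ\rho$ is geometric for every algebraic representation $r$. It suffices to check this for one faithful $r$.

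We will often use the following remark: if $V\otimes W$ and $W\neq0$ are geometric, then so is $V\subset V\otimes W\otimes W^*$.

\begin{Lem}\label{spread}
Let $Z$ be a normal integral $K$-variety with function field $F$. A geometric representation of $G_F$ extends to a lisse sheaf on a dense open subset of $Z$ whose stalk at each point $z$, closed or not, is a geometric representation of the Galois group of the residue field of $z$.
\end{Lem}
\begin{proof}
For $H^i_c(Y_{\ol F},\Ql)$ this follows from constructibility and proper base change. The property is preserved by sums, tensor products and duals. It passes to sub-quotients because $G_F$ surjects onto the fundamental group of each dense open subset.
\end{proof}

\begin{Lem}\label{descent}
Let $L$ be a finitely generated extension of $F$. A representation $V$ of $G_F$ is geometric if and only if $V|_{G_L}$ is.
\end{Lem}
\begin{proof}
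One direction is base change. Suppose that $V|_{G_L}$ is geometric. Lemma \ref{spread}, applied to an $F$-variety with function field $L$ and to a closed point, reduces us to the case where $L/F$ is finite. An $L$-variety is then also an $F$-variety, and this has the effect of inducing its cohomology. Hence every geometric representation of $G_L$ is a sub-quotient of $W|_{G_L}$ for some geometric representation $W$ of $G_F$. It follows that $V$ is a sub-quotient of $W\otimes\Ql[G_F/G_L]$, which is geometric.
\end{proof}

In particular, representations with finite image are geometric.

\begin{Lem}\label{weil}
If $\alpha$ is a Weil number, then it is an eigenvalue of Frobenius on a Tate twist of the cohomology of an abelian variety over $\Fp$. In particular, $\alpha^{\deg}$ is geometric.
\end{Lem}
\begin{proof}
Let $w$ be the weight of $\alpha$. For large $N$, the number $\beta=p^{1/2}(\alpha p^{-w/2})^{1/N}$ is an algebraic integer and a Weil number of weight $1$. By Honda-Tate theory \cite{Tat71}, $\beta$ and $p^{1/2}$ occur in the $H^1$ of abelian varieties over $\Fp$. We have $\alpha=\beta^N(p^{1/2})^{w-N}$.
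\end{proof}

\subsection{Geometric trace functions}
Let $Z$ be an $\Fp$-variety. By a \emph{function} on $Z$ we mean a $\Ql$-valued function on the pairs $(k,z)$ with $z\in Z(k)$. Let $\mcl{C}(Z)$ be the class of constructible $\Ql$-sheaves on $Z$ such that, at every point of $Z$, the irreducible constituents of the stalk are geometric. Let $R(Z)$ be the $\Q$-span of the Frobenius trace functions of these sheaves.

The set $R(Z)$ is a ring, and these rings are stable under pull-back. It contains the indicator functions of constructible subsets and the functions $|k|^{\pm1/2}$. For a function $\phi$, let $\psi^j\phi(k,z)$ be the value of $\phi$ at $z$ viewed over the extension of $k$ of degree $j$. The operator $\psi^j$ preserves $R(Z)$, since it is a polynomial in exterior powers. For a morphism $\pi:Z\to Z'$, let $\pi_!\phi(k,z')$ be the sum of the $\phi(k,z)$ over the points $z\in Z(k)$ above $z'$.

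\begin{Lem}\label{push}
We have $\pi_!R(Z)\subset R(Z')$.
\end{Lem}
\begin{proof}
By the trace formula it is enough to show that the $R^i\pi_!$ send $\mcl{C}(Z)$ to $\mcl{C}(Z')$. By proper base change, we may replace $Z'$ by the spectrum of a field $K$. By induction on $\dim Z$, we may replace $Z$ by any dense open subset. We are thus reduced to a lisse sub-quotient $\mcl F$ of $\mcl G=R^jh_*\Ql(a)$, with $h:Y\to Z$ smooth and projective and $(Z_{\ol K})_{\mathrm{red}}$ smooth.

The sheaf $\mcl G$ is semi-simple on $Z_{\ol K}$ by \cite[3.4.13]{Del80}. The exact sequences relating $\mcl F$ to $\mcl G$ therefore give short exact sequences in cohomology, and $H^i_c(Z_{\ol K},\mcl F)$ is a sub-quotient of $H^i_c(Z_{\ol K},\mcl G)$ as a representation of $G_K$. The latter is a sub-quotient of $H^{i+j}_c(Y_{\ol K},\Ql(a))$, because the Leray spectral sequence degenerates by the hard Lefschetz theorem (\cite{Del68}, \cite[4.1.1]{Del80}).
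\end{proof}

\begin{Lem}\label{euler}
Let $A\in R(Z)[[u_1,\ldots,u_r]]$ have constant term $1$. For $z'\in Z'(k)$, form the product
\[\prod_{z}A(k(z),z)\bigl(u_1^{\deg z},\ldots,u_r^{\deg z}\bigr)\]
over the closed points $z$ of the $k$-variety $Z_{z'}$, where $\deg z=[k(z):k]$. Each coefficient of this product, as a function of $(k,z')$, belongs to $R(Z')$.
\end{Lem}
\begin{proof}
For $\phi\in R(Z)$ and a monomial $\underline u\neq1$, put $\Exp(\phi\,\underline u)=\exp(\sum_{j\geq1}\psi^j\phi\cdot\underline u^j/j)$. By successive approximation, $A$ is a convergent product of such series. Taking logarithms and grouping points into Frobenius orbits shows that the Euler product of $\Exp(\phi\,\underline u)$ is $\Exp(\pi_!\phi\cdot\underline u)$. We conclude by lemma \ref{push}.
\end{proof}

\begin{Lem}\label{cancel}
Let $M$ be an irreducible representation of $G_L$ with connected monodromy group, and let $a$ be the character of $M\oplus M^*$. Suppose that $\kappa\neq0$ and $a\kappa$ are both $\Q$-linear combinations of characters of geometric representations. Then $M$ is geometric.
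\end{Lem}
\begin{proof}
Suppose that it is not. If $U$ is irreducible and geometric, then $M\otimes U$ is semi-simple by Chevalley's theorem. It has no geometric constituent $U'$, since $M$ would be a quotient of $U'\otimes U^*$. The same holds for $M^*\otimes U$. Linear independence of characters now gives $a\kappa=0$.

Let $H$ be the monodromy group of the sum of $M$ and of the representations occurring in $\kappa$. Then $a$ and $\kappa$ are regular functions on $H$ with zero product. Each connected component of $H$ maps onto the monodromy group of $M$, so $a$ vanishes identically on none of them. Hence $\kappa=0$, a contradiction.
\end{proof}

\section{A Hecke operator built from the adjoint local system}

\subsection{Minuscule representations}\label{minuscule}
Let $G$ be a simply connected almost simple group over $\Ql$. Each non-trivial character of the center of $G$ is the central character of a minuscule representation. We fix such a representation $E$, of dimension $n$. Its highest weight $\omega$ is a fundamental weight. The tensor product of a minuscule representation with an irreducible one is multiplicity free, so that
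\[\End(E)=\mathbf 1\oplus W_1\oplus\cdots\oplus W_m,\]
where the $W_i$ are non-trivial, irreducible and pairwise non-isomorphic representations of $G^{\ad}$.

\begin{Lem}\label{recognize}
Let $\Gamma$ be a group with a normal subgroup $\Gamma_0$, and let $\rho:\Gamma\to G(\Ql)$ be such that $\rho(\Gamma_0)$ is Zariski dense. Let $\sigma$ be an $n$-dimensional semi-simple representation of $\Gamma$. If each $W_i$ occurs in $\End(\sigma)$ as a representation of $\Gamma_0$, then $\sigma\simeq E\otimes\chi$ or $\sigma\simeq E^*\otimes\chi$ for a character $\chi$ of $\Gamma$.
\end{Lem}
\begin{proof}
The restriction of $\End(\sigma)$ to $\Gamma_0$ is semi-simple and contains $\mathbf 1$ and all the $W_i$. By counting dimensions, it is isomorphic to $\End(E)$. This identifies the Zariski closure of $\Gamma_0$ in $\PGL(\sigma)\subset\GL(\End(\sigma))$ with $G^{\ad}$. The resulting map $G^{\ad}\to\PGL(\sigma)$ lifts to a representation $r$ of $G$ with $\End(r)\simeq\End(E)$. So $r$ is irreducible, and its highest weight $\lambda$ satisfies $\lambda+\lambda^*=\omega+\omega^*$, where $*$ denotes duality. Since $*$ permutes the fundamental weights, $\lambda$ is $\omega$ or $\omega^*$.

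The projective representations attached to $\sigma$ and to $r\circ\rho$ agree on $\Gamma_0$. The image of $\Gamma_0$ has trivial centralizer in $\PGL_n$, by Schur's lemma and because $G$ has no non-trivial character. They therefore agree on $\Gamma$.
\end{proof}

\subsection{Lafforgue's theorem}\label{lafforgue}
Let $C$ be a smooth, projective, geometrically connected curve of genus $g$ over a field $k$ with $q$ elements. Let $D\subset C(k)$ be non-empty and put $X=C\setminus D$. Let $\A$ be the ring of ad\`eles of $k(C)$. Let $\K\subset\PGL_n(\A)$ be the product of the standard maximal compact subgroups at the places of $X$ and the standard Iwahori subgroups at the places of $D$; we give it volume $1$. Let $\hh$ be the restricted tensor product of the spherical Hecke algebras at the places of $X$. We view its elements as functions on $\PGL_n(\A)$, using the indicator functions of the Iwahori subgroups at $D$. The algebra $\hh$ acts on
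\[\mcl A=L^2\bigl(\PGL_n(k(C))\backslash\PGL_n(\A)/\K\bigr).\]

For a closed point $z$ of $X$ and a regular class function $\theta$ on $\SL_n$, let $\Sat_z(\theta)\in\hh$ be the element with Satake transform $\theta$ at $z$. The double cosets at $z$ are indexed by the sequences of integers $\lambda=(\lambda_1\geq\cdots\geq\lambda_n=0)$, which are the dominant weights of $\SL_n$. If $\theta$ is the character of a representation, then the value of $\Sat_z(\theta)$ at $\lambda$ is a Laurent polynomial in $|k(z)|^{1/2}$ with integer coefficients which depends only on $\theta$ and $\lambda$. It is zero unless $\lambda$ is a weight of that representation (see \cite[ch. V]{Mac95}).

A \emph{parameter} is a semi-simple lisse Weil sheaf $\sigma$ of rank $n$ on $X$, with trivial determinant, on which the inertia groups at $D$ act unipotently. In particular it is tame. It defines a character $f\mapsto f(\sigma)$ of $\hh$, sending $\Sat_z(\theta)$ to $\theta(\sigma(\Fr_z))$.

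\begin{Thm}\label{spectrum}
The space $\mcl A$ is a direct integral of spaces on which $\hh$ acts through parameters. The part belonging to irreducible parameters is the space of cusp forms, which is finite-dimensional. Every irreducible parameter occurs in it, and its Frobenius eigenvalues are Weil numbers of weight $0$.
\end{Thm}

This combines known results. By the spectral decomposition \cite[ch. VI]{MW95}, the representations which contribute to $\mcl A$ are sub-quotients of representations induced from twists of cuspidal representations of Levi subgroups. These cuspidal representations are unramified on $X$ and have Iwahori-fixed vectors at $D$. By \cite[VI.9, VII.5]{Laf02}, cuspidal representations of this kind correspond bijectively to irreducible Weil sheaves on $X$ with unipotent inertia at $D$. The last assertion is \cite[VII.6]{Laf02}.

A \emph{flagged bundle} is a vector bundle $\mcl E$ of rank $n$ on $C$ with a complete flag in its fiber at each point of $D$. An element $h\in\GL_n(\A)$ defines a flagged bundle $\mcl E$. The value at $(h,h)$ of the kernel of $f\in\hh$ acting on $\mcl A$ is the finite sum
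\[\kappa_f(\mcl E)=\sum_{\gamma\in\PGL_n(k(C))}f(h^{-1}\gamma h).\]
It depends only on $\mcl E$ up to twisting by line bundles, and it vanishes if $f$ acts on $\mcl A$ by zero.

\subsection{The operator}\label{operator}
We keep the notation of paragraphs \ref{minuscule} and \ref{lafforgue}. Let $\rho:\pi_1(X)\to G(\Ql)$ be such that $\rho(\pi_1(X_{\ol k}))$ is Zariski dense and the inertia groups at $D$ have unipotent image. We regard representations of $G$ as sheaves on $X$. Consider the following power series, whose coefficients are class functions of $t\in\SL_n$:
\[\theta_z(u_1,\ldots,u_m)=\prod_{i=1}^m\det\bigl(1-u_i\,\Ad(t)\otimes\rho(\Fr_z)\ \big|\ \mathfrak{gl}_n\otimes W_i^*\bigr)^{-1}.\]
Put $d=n^4(2g+|D|)$, and let $f\in\hh$ be the coefficient of $(u_1\cdots u_m)^d$ in
\[\prod_{z}\Sat_z\bigl(\theta_z(u_1^{\deg z},\ldots,u_m^{\deg z})\bigr),\]
the product being over the closed points of $X$. For distinct $x,y\in X(k)$, put
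\[f_{x,y}=f\cdot\Sat_x(\tr t)\cdot\Sat_y(\tr t^{-1}).\]
These elements depend only on the image of $\rho$ in $G^{\ad}$. Let $a(x,y)$ be the trace of Frobenius on $(E_x\otimes E_y^*)\oplus(E_x^*\otimes E_y)$.

\begin{Lem}\label{eigenvalue}
There is a constant $c\neq0$ with the following property. If $\sigma$ is $E\otimes\chi$ or $E^*\otimes\chi$, where $\chi$ is a character of $\Pic(C)/n\Pic(C)$, then $f(\sigma)=c$. For all other parameters, $f(\sigma)=0$.
\end{Lem}
\begin{proof}
By construction, $f(\sigma)$ is the product over $i$ of the coefficients of $u^d$ in the $L$-functions $L(X,\End(\sigma)\otimes W_i^*,u)$. The curve $X$ is affine and the sheaves are tame of rank at most $n^4$. Hence $H^0_c=0$ and
\[\dim H^1_c\leq n^4(2g-2+|D|)+\dim H^2_c.\]
If $W_i$ does not occur in $\End(\sigma)$ on $X_{\ol k}$, then $H^2_c=0$ and the $L$-function is a polynomial of degree less than $d$. So $f(\sigma)\neq0$ implies, by lemma \ref{recognize}, that $\sigma$ is a twist of $E$ or $E^*$ by a character $\chi$. Comparing determinants gives $\chi^n=1$, and comparing the actions of inertia shows that $\chi$ is unramified at $D$. By class field theory, $\chi$ is a character of $\Pic(C)/n\Pic(C)$.

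For such a $\sigma$ we have $\End(\sigma)\simeq\End(E)$, and the $i$-th $L$-function is $P_i(u)/(1-qu)$ with $P_i$ independent of $\sigma$ and of degree at most $d$. Its coefficient of $u^d$ is $q^dP_i(1/q)$. This is not zero, since $\End(E)\otimes W_i^*$ is pure of weight $0$, so that $H^1_c$ has weights at most $1$ by \cite[3.3.4]{Del80}.
\end{proof}

\begin{Prop}\label{kernel}
There is an integer $b$, depending only on $n$, $g$ and $|D|$, such that the following hold.
\begin{itemize}
\item[(i)] If $\mcl O(x-y)\in n\Pic(C)$, then $\kappa_{f_{x,y}}(\mcl E)+\kappa_{f_{y,x}}(\mcl E)=a(x,y)\,\kappa_f(\mcl E)$ for every flagged bundle $\mcl E$.
\item[(ii)] We have $\kappa_f(\mcl E)\neq0$ for some flagged bundle $\mcl E$ which is a subsheaf of $\mcl O_C^n$ of colength at most $b$.
\end{itemize}
\end{Prop}
\begin{proof}
Under the hypothesis of (i), the characters $\chi$ of lemma \ref{eigenvalue} satisfy $\chi(\Fr_x)=\chi(\Fr_y)$. The element $f_{x,y}+f_{y,x}-a(x,y)f$ therefore vanishes at every parameter, and acts on $\mcl A$ by zero. This proves (i).

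By lemma \ref{eigenvalue} and theorem \ref{spectrum}, $f$ acts as $c$ times the orthogonal projector onto a non-zero space of cusp forms. If $(\varphi_j)$ is an orthonormal basis of this space, then $\kappa_f(\mcl E)=c\sum_j|\varphi_j(\mcl E)|^2$. It remains to bound the support of a cusp form $\varphi$, which is done by a standard argument.

Suppose that two consecutive Harder-Narasimhan slopes of $\mcl E$ differ by more than $2g-2+|D|$, and let $\mcl E'$ be the corresponding sub-bundle. Serre duality gives $H^1(C,\mcl{H}om(\mcl E/\mcl E',\mcl E')(-D))=0$. If $N$ is the unipotent radical of the stabilizer of the generic fiber of $\mcl E'$, this says that $N(\A)=N(k(C))\cdot(N(\A)\cap h\K h^{-1})$. Thus $\varphi(\mcl E)$ equals a constant term of $\varphi$, which is zero.

So if $\varphi(\mcl E)\neq0$, and if we twist $\mcl E$ by a multiple of a point $z_0\in D$ so that $0\leq\deg\mcl E<n$, then the slopes of $\mcl E$ are bounded in terms of $n$, $g$ and $|D|$. Hence $\mcl E^*(jz_0)$ is generated by its global sections for some $j$ depending only on these. Sections which form a basis at $z_0$ give an embedding $\mcl E(-jz_0)\to\mcl O_C^n$, of colength at most $nj$.
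\end{proof}

\section{Geometric $\ell$-adic tensor products and Schur representations}

\subsection{The kernel in a family of curves}\label{family}
Let $G$ and $E$ be as in paragraph \ref{minuscule}. Let $S$ be a smooth connected $\Fp$-variety and let $C\to S$ be a smooth projective family of geometrically connected curves of genus $g$. Let $D$ be a non-empty finite set of disjoint sections, and let $X$ be the complement of their union. Let $\rho:\pi_1(X)\to G(\Ql)$ satisfy the following conditions.
\begin{itemize}
\item[(a)] For every $k$ and every $s\in S(k)$, the restriction of $\rho$ to $X_s$ satisfies the hypotheses of paragraph \ref{operator}.
\item[(b)] The stalk of $\Ad\circ\rho$ at every point of $X$ is geometric.
\end{itemize}
By (b), every representation of $G^{\ad}$ defines a sheaf in $\mcl C(X)$.

Let $B\to S$ be the scheme of flagged subsheaves $\mcl E\subset\mcl O^n$ of colength at most $b$ on the fibers of $C$. It is a product of flag bundles over a relative Quot scheme, so it is of finite type. Let $P\to S$ be the scheme of triples $(x,y,\mcl M)$, where $x$ and $y$ are distinct points of a fiber of $X$ and $\mcl M$ is a point of its Jacobian with $\mcl M^{n}=\mcl O(x-y)$. Multiplication by $n$ on an abelian scheme is finite and surjective, even if $p$ divides $n$. So $P$ is finite and surjective over the complement of the diagonal in $X\times_SX$.

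Applying paragraph \ref{operator} to each fiber, we define two functions on $B\times_SP$:
\[\kappa=\kappa_f(\mcl E),\qquad\kappa'=\kappa_{f_{x,y}}(\mcl E)+\kappa_{f_{y,x}}(\mcl E).\]

\begin{Prop}\label{geomkernel}
The functions $\kappa$ and $\kappa'$ belong to $R(B\times_SP)$.
\end{Prop}
\begin{proof}
We first parametrize the elements $\gamma$ in the sum which defines the kernel. An element $\gamma$ of the projective linear group of the generic fiber of $\mcl E$ spans a line sub-bundle $\mcl L\subset\mcl{E}nd(\mcl E)$. Its double coset $\lambda(\gamma,z)$ at a place $z$ is given by the elementary divisors of a local generator of $\mcl L$. It lies in the Iwahori subgroup at $z\in D$ if and only if the fiber $\mcl L_z$ is spanned by an automorphism of $\mcl E_z$ which preserves the flag. Writing $|\lambda|=\sum\lambda_i$ and taking determinants, we get
\[-n\deg\mcl L=\sum_z|\lambda(\gamma,z)|\deg z.\]
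A coefficient of total degree $j$ in $\theta_z$ involves only weights of $\mathfrak{gl}_n^{\otimes j}$, and these satisfy $|\lambda|\leq nj$. The factors $\tr t$ and $\tr t^{-1}$ increase this bound by $1$ and $n-1$. So only those $\gamma$ with $\deg\mcl L\geq-md-1$ contribute.

Let $I\to B\times_SP$ be the scheme of line sub-bundles $\mcl L\subset\mcl{E}nd(\mcl E)$ of degree at least $-md-1$ which satisfy the above condition at $D$. Such an $\mcl L$ is generically invertible, since $D$ is not empty, and so has degree at most $0$. The scheme $I$ is thus locally closed in a Quot scheme of finite type. By lemma \ref{push}, it suffices to show that the values of $f$, $f_{x,y}$ and $f_{y,x}$ at $h^{-1}\gamma h$ define elements of $R(I)$.

Put $Z=I\times_SX$. The function $\lambda$ on $Z$ takes finitely many values. It is constructible, because it is determined by the ranks of a generator of $\mcl L$ on the quotients $\mcl E/\mcl E(-jz)$. For $(\gamma,z)\in Z(k)$, let $\Theta(k,(\gamma,z))$ be the value at $\lambda(\gamma,z)$ of $\Sat_z(\theta_z(u_1,\ldots,u_m))$. Each coefficient of $\theta_z$ is the character of a fixed representation of $\SL_n\times G^{\ad}$, evaluated at $(t,\rho(\Fr_z))$. On a level set of $\lambda$, each coefficient of $\Theta$ is therefore a finite sum of trace functions of representations of $G^{\ad}$, multiplied by Laurent polynomials in $|k|^{1/2}$. Hence $\Theta\in R(Z)[[u_1,\ldots,u_m]]$. Its constant term is $1$ where $\lambda=0$.

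Let $v$ be one more variable. Put $A=\Theta$ where $\lambda=0$, and $A=1+v\Theta$ where $\lambda\neq0$. Let $I_j\subset I$ be the constructible set of those $\gamma$ for which $\lambda(\gamma,z)\neq0$ at exactly $j$ geometric points $z$; finitely many $I_j$ cover $I$. On $I_j$, the value $f(h^{-1}\gamma h)$ is the coefficient of $v^j(u_1\cdots u_m)^d$ in the Euler product of $A$ along $Z\to I$. By lemma \ref{euler}, it defines an element of $R(I)$.

For $f_{x,y}$, the argument is the same after multiplying $\theta_z$ by $\tr t$ on the section $z=x$ and by $\tr t^{-1}$ on the section $z=y$. The case of $f_{y,x}$ is symmetric.
\end{proof}

\begin{Prop}\label{twopoints}
The generic stalk of $E\boxtimes E^*$ on $X\times_SX$ is geometric.
\end{Prop}
\begin{proof}
Stratify $B\times_SP$ by finitely many smooth connected varieties, on each of which $\kappa$ and $\kappa'$ are $\Q$-linear combinations of trace functions of lisse sheaves in $\mcl C$. By proposition \ref{kernel}(ii), every point of $P(k)$ lifts to a $k$-point at which $\kappa\neq0$. So there is a stratum which dominates $X\times_SX$ and on which $\kappa$ is not identically zero. Let $L$ be its function field. On $G_L$, we obtain virtual characters $\kappa\neq0$ and $\kappa'$ with geometric constituents. By proposition \ref{kernel}(i) and the Chebotarev density theorem, $\kappa'=a\kappa$, where $a$ is the character of $M\oplus M^*$ and $M$ is the pull-back of $E\boxtimes E^*$.

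By (a), the image of $\pi_1(X\times_SX)$ in $G\times G$ is Zariski dense. The image of $G_L$ is an open subgroup of it, so it is dense as well. Thus $M$ is irreducible, with connected monodromy group. Lemma \ref{cancel} shows that $M$ is geometric over $L$, and we conclude by lemma \ref{descent}.
\end{proof}

\subsection{Simply connected monodromy groups}

\begin{Lem}\label{lift}
Let $U$ be a direct sum of irreducible representations $U_i$ of $G_F$, such that each $\det U_i$ has finite order and each $\End(U_i)$ is geometric. There are a finite Galois extension $F'/F$, a simply connected semi-simple group $G$ and a homomorphism $\rho:G_{F'}\to G(\Ql)$ with Zariski dense image such that:
\begin{itemize}
\item[(i)] $U|_{G_{F'}}$ is of the form $r\circ\rho$, and $\Ad\circ\rho$ is geometric;
\item[(ii)] the class of representations of the form $r\circ\rho$ is stable under conjugation by $G_F$.
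\end{itemize}
\end{Lem}
\begin{proof}
Choose a finite Galois extension $F'/F$ such that $G_{F'}$ has torsion-free image in each $\GL(U_i)$. Choose a model $X$ of $F$ on which the $\End(U_i)$ are lisse and over which $F'$ is \'etale. The kernel of $G_F\to\pi_1(X)$ lies in $G_{F'}$ and acts on $U_i$ by scalars, which are roots of unity. So it acts trivially, and the $U_i$ are lisse on $X$. By paragraph \ref{notation}, the identity component $H$ of the monodromy group of $U$ is semi-simple.

Let $G\to H$ be the universal cover. It is a local isomorphism of $\ell$-adic Lie groups, so after enlarging $F'$ we obtain a lift $\rho$. We have $\Ad\circ\rho\subset\bigoplus\End(U_i)$, which gives (i). An element of $G_F$ acts on $H$ by conjugation, hence on $G$. The conjugate of $\rho$ by this element differs from the transform of $\rho$ by this automorphism by a character with values in the center of $G$. Enlarging $F'$ so as to kill these characters, for a set of representatives of $\Gal(F'/F)$, gives (ii).
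\end{proof}

\begin{Thm}\label{sc}
Let $G$ be a simply connected semi-simple group over $\Ql$ and let $\rho:G_F\to G(\Ql)$ have Zariski dense image. If $\Ad\circ\rho$ is geometric, then $r\circ\rho$ is geometric for every algebraic representation $r$ of $G$.
\end{Thm}
\begin{proof}
We argue by induction on the transcendence degree $e$ of $F$. If $e=0$, then $G$ is trivial. Let $e\geq1$. We may suppose that $G$ is almost simple, and by lemma \ref{descent} we may replace $F$ by a finite extension at any time. The representations of $G^{\ad}$ are geometric. If $r$ has the same central character as a minuscule representation $E$, then $r\otimes E^*$ is one of them. So it suffices to show that each minuscule $E$ is geometric.

We may suppose that $\rho$ is trivial modulo $\ell^2$ on a lattice in a faithful representation. Its image is then a torsion-free pro-$\ell$ group, and $\rho$ has the same kernel as $\Ad\circ\rho$. We may also suppose that $F$ is the function field of a smooth, projective, geometrically connected curve $C_K$ over a field $K$ of transcendence degree $e-1$. By lemma \ref{spread}, after a further finite extension, we can spread $C_K$ out to a family $X\subset C\to S$ as in paragraph \ref{family}, over a model $S$ of $K$, in such a way that $\rho$ factors through $\pi_1(X)$ and condition (b) holds.

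The Zariski closure of $\rho(\pi_1(X_{\ol K}))$ is normal in $G$. If it is finite, then it is trivial. In that case $\rho$ factors through $G_K$, and we conclude by lemma \ref{descent} and induction. Otherwise it is $G$. The pro-$\ell$ fundamental groups of the geometric fibers of $X\to S$ are invariant under specialization \cite[XIII]{SGA1}, so every geometric fiber has Zariski dense monodromy. On a closed fiber, the eigenvalues of inertia at $D$ are roots of unity by Grothendieck's monodromy theorem. They are congruent to $1$ modulo $\ell^2$, hence equal to $1$. So condition (a) holds.

By proposition \ref{twopoints} and lemma \ref{spread}, the sheaf $E\boxtimes E^*$ has geometric stalks on a dense open subset of $X_K\times_KX_K$. Choose a closed point $y$ of $X_K$, with residue field $K'$, such that this subset meets $X_K\times\{y\}$. Then $E\otimes E_y^*$ is a geometric representation of $G_{FK'}$. Let $U$ be an irreducible constituent of the representation $E_y$ of $G_{K'}$. Since $E\otimes U^*$ is geometric, it remains to show that $U$ is.

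By (b), $\End(U)$ is geometric. The representation $U$ is lisse on a model of $K'$ which maps to $X$, and its Frobenius eigenvalues are Weil numbers of weight $0$, by theorem \ref{spectrum} applied to $E$ on the fibers of $X\to S$. By paragraph \ref{notation}, we can therefore write $U=U_0\otimes\alpha^{\deg}$, where $\det U_0$ has finite order and $\alpha$ is a Weil number of weight $0$. The field $K'$ has transcendence degree $e-1$, so lemmas \ref{lift} and \ref{descent} and the induction hypothesis show that $U_0$ is geometric. By lemma \ref{weil}, so is $U$.
\end{proof}

Together with lemmas \ref{lift} and \ref{descent}, the theorem gives the following.

\begin{Cor}\label{key}
Let $U$ be an irreducible representation of $G_F$ whose determinant has finite order. If $\End(U)$ is geometric, then so is $U$.
\end{Cor}

\begin{Cor}\label{serre}
Let $V$ be a semi-simple geometric representation of $G_F$. Over a finite extension of $F$, it factors through a geometric homomorphism with Zariski dense image in a connected reductive group $H$ whose derived group is simply connected.
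\end{Cor}
\begin{proof}
Write $V=\bigoplus U_i\otimes\alpha_i^{\deg}$, with $U_i$ irreducible and $\det U_i$ of finite order. The $\alpha_i$ are Weil numbers by purity. Let $G$ be given by lemma \ref{lift}, and let $T$ be the monodromy group of $\bigoplus\alpha_i^{\deg}$, which is a torus over a finite extension. The homomorphism to $H=G\times T$ is geometric by theorem \ref{sc} and lemma \ref{weil}. Its image is dense because $G$ has no non-trivial commutative quotient.
\end{proof}

Every central extension of such a group $H$ by a torus splits. Indeed, the derived group of the extension maps isomorphically onto that of $H$, so the central torus embeds in the abelianization of the extension, and is a direct factor of it. Consequently, a geometric homomorphism with reductive monodromy group has a geometric lift through any central extension by a torus, over a finite extension of $F$. This is the lifting property considered in \cite{Pat19}.

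\subsection{Tensor products and Schur functors}

\begin{Thm}\label{tensor}
Let $V$ and $V'$ be non-zero $\Ql$-linear representations of $G_F$. If $V\otimes V'$ is geometric, then $V(\mu^{-1})$ and $V'(\mu)$ are geometric for some character $\mu:G_F\to\Ql^\times$.
\end{Thm}
\begin{proof}
Let $U\subset V$ be an irreducible sub-representation. Then $U\otimes V'$ is geometric, and so is $\End(U)\subset\End(U\otimes V')$. Choose $\mu$ such that the determinant of $U(\mu^{-1})$ has finite order. By corollary \ref{key}, $U(\mu^{-1})$ is geometric. As $U(\mu^{-1})\otimes V'(\mu)$ is geometric, so is $V'(\mu)$. As $V(\mu^{-1})\otimes V'(\mu)$ is geometric, so is $V(\mu^{-1})$.
\end{proof}

\begin{Cor}\label{schur}
Let $u$ be a partition such that $\Schur^u(V)$ has dimension at least $2$. If $\Schur^u(V)$ is geometric, then $V(\mu^{-1})$ is geometric for some character $\mu$.
\end{Cor}
\begin{proof}
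The kernel of the action of $\GL(V)$ on $\Schur^u(V)$ is central. So $V\otimes V^*$ is a representation of the image of $\GL(V)$, of which $\Schur^u(V)$ is a faithful representation. Hence $V\otimes V^*$ is geometric, and theorem \ref{tensor} applies.
\end{proof}

The hypothesis on the dimension is the condition $\dim V\geq r(u)$ of \cite{DM13}. It holds for $\Sym^j(V)$ when $j\geq1$ and $\dim V\geq2$, and for $\Lambda^j(V)$ when $0<j<\dim V$.

\begin{Cor}\label{spin}
Let $Y/F$ be smooth and projective, and let $V$ be a sub-quotient of $H^{2i}(Y_{\ol F},\Ql(i))$ with an invariant non-degenerate quadratic form. Then $V$ lifts to $\Spin(V)$ over a finite extension of $F$, and the spin representations of any such lift are geometric.
\end{Cor}
\begin{proof}
A lift exists on an open subgroup, because $\Spin(V)\to\SO(V)$ is a local isomorphism. Let $\Sigma$ be a spin representation. Then $\Sigma\otimes\Sigma$ is a representation of $\SO(V)$, so it is geometric and pure of weight $0$. By theorem \ref{tensor}, some twist $\Sigma(\mu^{-1})$ is geometric, and then so is $\mu^2$. Hence $\mu$ is $\alpha^{\deg}$ up to a character of finite order, where $\alpha^2$ is a Weil number. If a constituent of $\Sigma(\mu^{-1})$ has weight $w\in\Z$, then $\alpha^2$ has weight $-2w$. So $\alpha$ is a Weil number, and $\mu$ and $\Sigma$ are geometric.
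\end{proof}

\section{Geometric $p$-adic tensor products and Schur representations}\label{padic}

In this section, representations are $\Qpbar$-linear unless they are said to be $\ell$-adic. For $Y/F$ smooth and projective, put
\[H^i(Y_{\ol F},\Q_p(j))=\bigl(H^i_{\cris}(Y_{\ol F}/W(\ol F))\otimes\Q\bigr)^{\varphi=p^j}.\]
For $j=0$ this is $p$-adic \'etale cohomology. A representation of $G_F$ is \emph{geometric} if it is a sub-quotient of a finite sum of such spaces, tensored with $\Qpbar$. This class is stable under tensor products and duals, by the K\"unneth formula and Poincar\'e duality. For finite separable extensions, lemma \ref{descent} holds with the same proof.

\subsection{Overconvergent $F$-isocrystals}\label{isoc}
Let $X$ be a model of $F$. By an \emph{isocrystal} we mean an overconvergent $F$-isocrystal on $X$ with coefficients in $\Qpbar$. These form a Tannakian category. We write $\alpha^{\deg}$ for the constant object of rank one with Frobenius $\alpha$. Fix an isomorphism $\Qpbar\simeq\Ql$. An isocrystal and a lisse $\ell$-adic sheaf are \emph{companions} if they have the same Frobenius polynomials at all closed points. We use the following results.

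\begin{itemize}
\item[(I1)] If $h:Y\to X$ is smooth and projective, then $R^ih_{\cris*}\mcl O$ is overconvergent (\cite{Laz16}, \cite{Amb23}). It is a companion of $R^ih_*\Ql$ by \cite{KM74}.
\item[(I2)] An irreducible isocrystal is a constant twist of one whose determinant has finite order, and the latter has an irreducible $\ell$-adic companion. A semi-simple isocrystal is determined by its Frobenius polynomials (\cite{Abe18}, \cite{AE19}, \cite{Ked22}).
\item[(I3)] The monodromy groups of semi-simple companions have isomorphic identity components and isomorphic groups of components \cite{DAd20}.
\end{itemize}

Choose a Weil number $\varpi\in\Qpbar$ of weight $0$ and valuation $1$, such as a ratio of the Frobenius eigenvalues of an ordinary elliptic curve over $\Fp$, and a compatible system of powers $\varpi^s$ for $s\in\Q$. On a dense open subset of $X$, an isocrystal $M$ has a slope filtration by convergent sub-objects. The twist by $(\varpi^{-s})^{\deg}$ of its graded piece of slope $s$ is unit-root, and so corresponds to a representation $\V_s(M)$ of $G_F$ by \cite{Cre87}. The functor $\V=\bigoplus_s\V_s$ is a graded fiber functor, compatible with finite separable extensions and automorphisms of $F$.

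If $M$ is a sub-quotient of $R^ih_{\cris*}\mcl O\otimes\alpha^{\deg}$ for a Weil number $\alpha$, then $\V(M)$ is geometric. To see this, apply lemma \ref{weil} to $\alpha\varpi^{-s}$ and take the product of $Y$ with the resulting abelian variety. Conversely, $H^i(Y_{\ol F},\Q_p(j))\otimes\Qpbar$ is $\V_0(R^ih_{\cris*}\mcl O\otimes(p^{-j})^{\deg})$.

The last result which we need is the parabolicity theorem \cite[thm. 1.1.1]{DAd23}, combined with Crew's description \cite{Cre92} of the monodromy of unit-root objects.

\begin{itemize}
\item[(I4)] Suppose that the monodromy group $G$ of $M$, for the fiber functor $\V$, is connected and semi-simple. Let $\nu$ be the rational cocharacter of $G$ given by the grading, and let $G_\nu$ be its centralizer. Then $G_F$ acts through $G_\nu$, and the image of $G_{F\ol{\mathbf F}_p}$ is Zariski dense in $G_\nu$.
\end{itemize}

\subsection{Tensor products of $p$-adic representations}

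\begin{Prop}\label{pserre}
Let $V$ be a semi-simple geometric representation of $G_F$. There are a finite Galois extension $F'/F$ with group $\Delta$, a connected reductive group $H$ with simply connected derived group, and a geometric homomorphism $\rho:G_{F'}\to H(\Qpbar)$ with Zariski dense image such that:
\begin{itemize}
\item[(i)] $V|_{G_{F'}}$ is of the form $r\circ\rho$;
\item[(ii)] the class of representations of the form $r\circ\rho$ is stable under conjugation by $G_F$, and the character group $X^*(H)$ has a basis which is permuted by $\Delta$.
\end{itemize}
\end{Prop}
\begin{proof}
By (I1) and (I2), each constituent of $V$ occurs in some $\V(M_i)\otimes\alpha_i^{\deg}$. Here $M_i$ is an irreducible isocrystal with determinant of finite order, obtained by twisting a constituent of some $R^jh_{\cris*}\mcl O$ by a Weil number, and $\alpha_i$ is a Weil number of valuation $0$. The $\ell$-adic companions $U_i$ of the $M_i$ are geometric, by (I1), the Chebotarev density theorem and lemma \ref{weil}.

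Lemma \ref{lift}, applied to $\bigoplus U_i$, gives $F'$ and $\rho_\ell:G_{F'}\to G(\Ql)$. Enlarge $F'$ so that the monodromy group $T$ of $\bigoplus\alpha_i^{\deg}$ is a torus. By theorem \ref{sc}, $\rho_\ell$ is geometric. Fix a faithful representation $r$ of $G$. On a small enough $\Delta$-stable model of $F'$, each constituent of $r\circ\rho_\ell$ is a constituent of a Tate twist of some $R^jh_*\Ql$. By (I1) and (I2), it is the companion of a constituent of the same twist of $R^jh_{\cris*}\mcl O$. So $r\circ\rho_\ell$ has a semi-simple companion $M$ such that $\V(M)$ is geometric. By (I3), the monodromy group of $M$ is connected, semi-simple and simply connected; we again call it $G$.

The objects of the Tannakian category $\mcl T$ generated by $M$ are the semi-simple companions of the representations which factor through $\rho_\ell$. Hence $\mcl T$ is stable under $\Delta$ and contains the constituents of the pull-backs of the $M_i$. Put $H=G_\nu\times T$. Its derived group is simply connected, since $G_\nu$ is a Levi subgroup of $G$. The homomorphism $\rho:G_{F'}\to H(\Qpbar)$ is geometric. It has dense image by (I4), as $G_{F'\ol{\mathbf F}_p}$ maps trivially to $T$. This gives (i) and the first half of (ii).

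The group $\Delta$ acts trivially on $X^*(T)$. Consider the characters of $G_{F'}$ which arise as the piece of largest slope of $\V(M')$, for an irreducible $M'$ in $\mcl T$. The set of these is stable under $\Delta$. For a choice of positive roots which makes $\nu$ dominant, it is the set of dominant weights orthogonal to the coroots of $G_\nu$. This is the free commutative monoid on the fundamental weights attached to the simple roots outside $G_\nu$. So $\Delta$ permutes these fundamental weights, which form a basis of $X^*(G_\nu)$.
\end{proof}

\begin{Thm}\label{ptensor}
Let $V$ and $V'$ be non-zero $\Qpbar$-linear representations of $G_F$. If $V\otimes V'$ is geometric, then $V(\mu^{-1})$ and $V'(\mu)$ are geometric for some character $\mu:G_F\to\Qpbar^\times$.
\end{Thm}
\begin{proof}
Let $U\subset V$ be irreducible. As in the proof of theorem \ref{tensor}, $\End(U)$ is geometric, and it is enough to find $\mu$ such that $U(\mu^{-1})$ is geometric. Apply proposition \ref{pserre} to the semi-simple representation $\End(U)$. The group $H$ acts on $\End(U)$ by algebra automorphisms. The resulting map $H\to\PGL(U)$ lifts to $\GL(U)$, by the remark following corollary \ref{serre}. Thus $U|_{G_{F'}}=U_0(\eta)$, where $U_0$ is a representation of $H$ and $\eta$ is a character of $G_{F'}$.

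We now descend $\eta$. For $\delta\in G_F$, the conjugate $U_0^\delta\simeq U_0(\eta/\eta^\delta)$ is also a representation of $H$. So $\eta/\eta^\delta$, which occurs in $U_0^\delta\otimes U_0^*$, lies in $X^*(H)$. These characters form a $1$-cocycle of $\Delta$. Since $X^*(H)$ is a permutation lattice, $H^1(\Delta,X^*(H))=0$. After twisting $U_0$ by a character of $H$, we may therefore suppose that $\eta$ is invariant under $\Delta$.

The composite of $\eta$ with the transfer is then a character $\chi$ of $G_F$ which restricts to $\eta^{|\Delta|}$. As in paragraph \ref{notation}, choose $\mu$ such that $\mu^{|\Delta|}\chi^{-1}$ has finite order. Then $\eta\mu^{-1}$ has finite order on $G_{F'}$. So $U(\mu^{-1})$ is geometric over $F'$, and hence over $F$.
\end{proof}

The proof of corollary \ref{schur} now gives the following.

\begin{Cor}
Let $V$ be a $\Qpbar$-linear representation of $G_F$ and let $u$ be a partition such that $\Schur^u(V)$ has dimension at least $2$. If $\Schur^u(V)$ is geometric, then $V(\mu^{-1})$ is geometric for some character $\mu$.
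\end{Cor}

\renewcommand\refname{References}
\end{document}
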